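\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\title{Diameter growth of the Ricci flow on geometric three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every immortal Ricci flow on a closed three-manifold of type $\R^3$, $\Nil$ or $\Sol$ has diameter $O(\sqrt t)$. It follows that the flow converges to a flat metric in the first case, and that its blowdown on the universal cover is the homogeneous expanding soliton in the other two. We also show that the diameter bound can fail on the product of a surface of genus two with a circle.
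\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the long-time behavior of the Ricci flow on closed three-manifolds which carry a Thurston geometry. The \emph{Ricci flow}, introduced by Hamilton \cite{Ha1}, is the equation
\begin{equation}\tag{RF}
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t)),\qquad g(0)=g_0,
\end{equation}
and a solution is \emph{immortal} if it exists for all $t\geq0$. Bamler \cite{Ba} proved that Perelman's flow with surgery \cite{Pe}, with suitable parameters, has only finitely many surgeries. Immortal solutions therefore describe the final stage of every flow that does not become extinct. Bamler also proved that every immortal solution on a closed three-manifold $M$ satisfies
\begin{equation}\label{curv}
|\Rm(g(t))|\leq C/t .
\end{equation}

Recall that a closed aspherical geometric three-manifold is of one of six types: $\R^3$, $\Nil$, $\Sol$, $\HH^2\times\R$, $\widetilde{\mathrm{SL}}_2$ or $\HH^3$, see \cite{Sco}. Lott \cite[Theorem 1.2]{Lo} showed that if an immortal solution satisfies \eqref{curv} and
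\begin{equation}\label{diam}
\diam(M,g(t))\leq C\sqrt t\qquad\text{for }t\geq1,
\end{equation}
then $M$ is geometric, and the lifts of $g(t)/t$ to the universal cover converge to a homogeneous expanding soliton determined by the type of $M$. He also showed that in this case $(M,g(t)/t)$ collapses to a point for the types $\R^3$ and $\Nil$, and to a circle or an interval for the type $\Sol$.

These results left open whether \eqref{diam} holds for every immortal flow on a geometric manifold. For the type $\HH^3$ it follows from Perelman's work. For the other types it has been verified under symmetry assumptions: for locally homogeneous metrics \cite{IJ}, for a class of metrics on $\Sol$ manifolds \cite{HI}, and by Lott and Sesum \cite{LS} for metrics on torus bundles which are invariant under the local torus action. For arbitrary metrics Bamler \cite{Ba} gave a qualitative description of the collapse, with errors that tend to zero at no specified rate. To our knowledge \eqref{diam} has remained open for all five collapsing types, and it was not known that an immortal flow on the three-torus must converge.

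We show that the answer is positive for the three solvable geometries and negative in general.

\begin{thm}\label{main}
Let $M$ be a closed three-manifold of type $\R^3$, $\Nil$ or $\Sol$. Then every immortal Ricci flow on $M$ satisfies \eqref{diam}. If $M$ is of type $\Sol$, then moreover
$$\mathrm{inj}(M,g(t))\geq C^{-1},\qquad C^{-1}\sqrt t\leq\mathrm{vol}(M,g(t))\leq C\sqrt t\qquad\text{for }t\geq1,$$
and at each large time a finite cover of $M$ is fibered by tori of diameter at most $C$.
\end{thm}

The difficulty is that \eqref{diam} is borderline. The flow collapses along tori, and for invariant metrics the base circle may grow exactly like $\sqrt t$. Errors that merely tend to zero give only $t^{1/2+o(1)}$, so we need errors that are integrable against $dt/t$.

We obtain them by the method which Angella and Tosatti \cite{AT} used on Inoue-Bombieri surfaces. They expand in Fourier series along the fibers of a bundle over the circle, bound the resulting small divisors by Liouville's theorem, and get uniform estimates by stretching the collapsing directions, following \cite{GTZ}. In our setting the divisors are the numbers $G^{-1}(\xi,\xi)$, where $G$ is the averaged metric on a fiber and $\xi\neq0$ is a Fourier mode. For the type $\Sol$, Liouville's inequality gives
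$$G^{-1}(\xi,\xi)\geq\frac{c}{|e_+|_G\,|e_-|_G},$$
where $e_\pm$ are the eigenvectors of the monodromy, and the logarithm of the denominator is almost a subsolution of the heat equation. For the other two types a second maximum principle replaces this inequality.

Combining Theorem \ref{main} with Lott's theorem and the stability of flat tori, we get:

\begin{cor}\label{kor}
Let $g(t)$ be an immortal Ricci flow on a closed three-manifold $M$.
\begin{enumerate}
\item If $M$ is of type $\R^3$, then $g(t)$ converges exponentially fast to a flat metric.
\item If $M$ is of type $\Nil$, then $(M,g(t)/t)$ collapses to a point, and its universal cover converges in the pointed Cheeger-Gromov sense to the $\Nil$ soliton.
\item If $M$ is of type $\Sol$, then $(M,g(t)/t)$ collapses to a circle or an interval, and its universal cover converges in the same sense to the $\Sol$ soliton.
\end{enumerate}
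\end{cor}

\bigskip

Our last theorem shows that \eqref{diam} does not extend to all geometric manifolds.

\begin{thm}\label{example}
Let $F$ be the closed orientable surface of genus two. There are an immortal Ricci flow $g(t)$ on $F\times\mathbb S^1$ and $\delta>0$ such that
$$\diam(F\times\mathbb S^1,g(t))\geq\delta\sqrt t\,\log t\qquad\text{for all large }t.$$
\end{thm}

The examples are warped products, a class whose long-time existence was proved in \cite{LS}. The circle has different lengths on the two sides of a short separating geodesic in $F$. This difference stretches the neck so quickly that the two lengths never equalize.

\bigskip

The plan of the paper is the following. Section \ref{s:bundles} collects facts on torus bundles and on collapsing. In Section \ref{s:collapse} we show that the flow collapses along tori whenever its diameter is at least of order $\sqrt t$. In Section \ref{s:fourier} we expand along these tori and estimate the length of the base. Theorem \ref{main} and Corollary \ref{kor} are proved in Section \ref{s:diam}, and Theorem \ref{example} in Section \ref{s:example}.

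\section{Torus bundles over the circle}\label{s:bundles}

\subsection{Construction}
For $A\in\mathrm{SL}(2,\Z)$ let $M_A$ be the mapping torus of $A$ acting on $\T^2$. Its fundamental group is $\Gamma=\Z^2\rtimes_A\Z$. Every closed manifold of type $\R^3$, $\Nil$ or $\Sol$ is finitely covered by some $M_A$ with
$$\tr A\geq2,\qquad A\equiv I\pmod 2,$$
see \cite{Sco}. The type is $\Sol$ exactly when $\tr A>2$. The conclusions of Theorem \ref{main} descend from a finite cover (for the injectivity radius, use \eqref{curv} and the volume of unit balls). So we prove it for $M=M_A$.

The group $\Gamma$ is a lattice in a Lie group whose exponential map is bijective, so square roots in $\Gamma$ are unique. Hence $\Gamma$ has no Klein bottle subgroup, because $bab^{-1}=a^{-1}$ implies $(ab)^2=b^2$. Since $\Gamma$ is solvable, cutting $M$ along an embedded $\pi_1$-injective torus gives either $\T^2\times[0,1]$ or two twisted interval bundles over the Klein bottle. The second case is excluded, so the torus is a fiber of some fibration of $M$ over the circle.

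Call a nontrivial element of $\Gamma$ \emph{primitive} if it is not a proper power. By the above, an essential simple loop on an embedded $\pi_1$-injective torus is primitive.

\subsection{Curvature bounds}
Fix an immortal flow $g(t)$ on $M$ and put $\hat g(t)=g(t)/t$. Constants may depend on the flow but not on time. By \eqref{curv}, Shi's estimates \cite{Shi} and the maximum principle,
\begin{equation}\label{shi}
|\nabla^k\Rm(\hat g(t))|\leq C_k\quad\text{for }t\geq1,\qquad R(g(t))\geq-\frac3{2t}.
\end{equation}
In particular $g(t)$ and $g(T)$ are uniformly equivalent for $1\leq T\leq t\leq2T$.

We call a time $t$ \emph{wide} if $\diam(M,\hat g(t))\geq a$. For the types $\R^3$ and $\Nil$ we take $a=1$. For the type $\Sol$, the group $\Gamma$ is not virtually nilpotent, so by Gromov's almost flat theorem \cite{Gr} we can choose $a>0$ such that every $t\geq1$ is wide.

\subsection{Collapsing with bounded curvature}
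A \emph{torus chart} at time $t$, centered at $p$, is a diffeomorphism from $(\R^2/\Lambda_0)\times(-r,r)$ onto an open set in $M$, taking $(0,0)$ to $p$, in which the matrix of $\hat g(t)$ has eigenvalues in $[\frac12,2]$ and $k$-th derivatives bounded by $C_k'$. The constants $r$ and $C'_k$ are fixed in terms of $a$ and \eqref{shi}, while the lattice $\Lambda_0$ is arbitrary. The \emph{size} of the chart is the diameter of $\R^2/\Lambda_0$. The chart is \emph{essential} if it is $\pi_1$-injective.

Let $t_i$ be wide times and $p_i\in M$. A subsequence of $(M,\hat g(t_i),p_i)$ has a pointed Gromov-Hausdorff limit $(X,p)$, of pure dimension $1$, $2$ or $3$. We use the following consequences of the fibration theorems of Fukaya and Cheeger-Fukaya-Gromov for orientable three-manifolds, see \cite{Fu} and \cite[\S\S1--4]{CFG}. They hold for large $i$.
\begin{itemize}
\item[(C1)] If $\dim X=3$, the injectivity radius at $p_i$ is bounded below.
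\item[(C2)] If $\dim X=2$, then $X$ is a surface with isolated cone points. A small disc $B$ around any point of $X$ is approximated by a solid torus in $M$. If $B$ contains no cone point, the solid torus is a circle bundle over $B$ with $2$-Lipschitz projection.
\item[(C3)] Let $Z_i\subset M$ be connected sets such that all limits with $p_i\in Z_i$ have dimension $1$. Then the $2$-neighborhood of $Z_i$ lies in a compact connected submanifold $W_i$, which is a torus bundle over a circle or an interval, possibly capped off at one or both ends. Each cap is a solid torus or a twisted interval bundle over the Klein bottle. If there is no cap, every point within distance $1$ of $Z_i$ is the center of a torus chart whose tori are fibers of $W_i$, and the sizes of these charts tend to zero. Their transition maps can be taken of the form
\begin{equation}\label{affine}
(x,y)\mapsto(Bx+b(y),\phi(y)),\qquad B\text{ a constant matrix}.
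\end{equation}
\end{itemize}

\subsection{Invariant metrics}
Consider a fibration $M\to\mathbb S^1$ with charts as in \eqref{affine}. Let $\Lambda\subset\Gamma$ be the fundamental group of the fiber and $V=\Lambda\otimes\R$. Each $v\in V$ defines a vector field $K_v$ on the universal cover $\tilde M$, constant in the charts and linear in $v$. For $v\in\Lambda$ the time-one flow of $K_v$ is the deck transformation $v$.

A metric $h$ is \emph{invariant} if all $K_v$ are Killing fields. It then induces a metric on the base circle, whose length we denote by $L$ and whose arclength parameter by $y$. The inner product $G(v,v)=h(K_v,K_v)$ on $V$ depends only on $y$, and locally $h=dy^2+G$. Write $'$ for $\partial_y$ and set
$$P=G^{-1}G',\qquad\E=\tr P^2=|P|^2 .$$
Both $P$ and $P'=G^{-1}G''-P^2$ are self-adjoint for $G$, and all norms are taken with respect to $G$. A direct computation gives
\begin{equation}\label{ricci}
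-2G^{-1}\Ric|_V=P'+\tfrac12(\tr P)P,\qquad-\Ric(\partial_y,\partial_y)=\tfrac12\tr P'+\tfrac14\E,
\end{equation}
and $\Delta f=f''+\frac12(\tr P)f'$ for functions of $y$.

\section{Collapsing along tori}\label{s:collapse}
The result of this section is qualitative, and is close to Bamler's description of the flow in \cite{Ba}. We prove it from \eqref{shi} alone. The use of minimal surfaces is due to Hamilton \cite{Ha2}, and the idea of gaining a small factor in finite covers to Bamler.

\subsection{Surfaces of small area}
\begin{lem}\label{surf}
For each $t\geq1$ there is an embedded stable minimal torus $\Sigma(t)$, homotopic to a fiber of $M_A$, of $g(t)$-area at most $Ct^{3/4}$. Moreover, there is $C_0$ depending only on $A$ such that, for large $t$, every class in $H_2(M;\Z/2)$ is represented by an embedded surface of $g(t)$-area at most $C_0t$.
\end{lem}
\begin{proof}
If a fixed closed surface $\Sigma$ is minimal at time $t$, the Gauss equation and \eqref{shi} give, at that time,
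\begin{equation}\label{ham}
\frac d{dt}\area(\Sigma)=-\frac12\int_\Sigma(R+|\mathrm{II}|^2)-2\pi\chi(\Sigma)\leq\frac3{4t}\area(\Sigma)-2\pi\chi(\Sigma).
\end{equation}
The least area $\mathcal A(t)$ in the homotopy class of the fiber is locally Lipschitz in $t$. It is attained by a minimal torus \cite{SY}, which is embedded since there are no Klein bottles \cite{FHS}. So $\mathcal A'\leq\frac3{4t}\mathcal A$ almost everywhere, which proves the first claim.

Choose $b$ such that every class in $H_2(M;\Z/2)$ contains an embedded surface, possibly disconnected or one-sided, whose first Betti number mod $2$ is at most $b$. Let $\mathcal A(t)$ now be the infimum of area among such surfaces in a given nonzero class. By \cite[Theorem 1 and Remark 3.27]{MSY}, a minimizing sequence subconverges to a disjoint union of embedded minimal surfaces with multiplicities. The components of odd multiplicity represent the same class and satisfy the same topological bound, so they realize $\mathcal A(t)$. By \eqref{ham} we have $\mathcal A'\leq\frac3{4t}\mathcal A+2\pi b$, and hence $\mathcal A\leq8\pi bt+Ct^{3/4}$.
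\end{proof}

\begin{lem}\label{nofat}
For every $\beta>0$ the following holds for large $t$. If an open subset of $(M,\hat g(t))$ is a circle bundle with primitive fibers over a Riemannian surface $B$, and the projection is $2$-Lipschitz, then $\area(B)\leq\beta$.
\end{lem}
\begin{proof}
If the class of the circles is not in $\Z^2\subset\Gamma$, each of them meets $\Sigma(t)$. Then $\area(B)\leq Ct^{-1/4}$.

Otherwise the class is a primitive vector of $\Z^2$. Fix $n$, and let $M_n$ be the cover of $M$ with group $n\Z^2\rtimes_A\Z$. It is diffeomorphic to $M$, so Lemma \ref{surf} applies to the lifted flow with the same $C_0$. Each circle lifts to $n$ circles, which represent primitive vectors of $n\Z^2$. Since $A\equiv I$ mod $2$, these are nonzero in $H_1(M_n;\Z/2)\simeq(\Z/2)^3$. So each of them meets one of three surfaces that represent a basis of $H_2(M_n;\Z/2)$. The area formula gives $n\area(B)\leq12C_0$ for $t$ large depending on $n$. It remains to take $n\geq12C_0/\beta$.
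\end{proof}

\subsection{The torus fibration}
\begin{prop}\label{fib}
At every large wide time $t$ there is a fibration of $M$ over the circle such that each point is the center of a fibered torus chart. The transition maps are as in \eqref{affine}, and the sizes of the charts tend to zero uniformly as $t\to\infty$.
\end{prop}
\begin{proof}
Let $t_i\to\infty$ be wide times. We first note that if the sets $Z_i$ in (C3) contain $\pi_1$-injective tori, then $W_i$ has no cap and its fibers are $\pi_1$-injective. Indeed, $W_i$ cannot be a solid torus. If $W_i$ is $\T^2\times[0,1]$ or a twisted interval bundle, then $\pi_1W_i$ is torsion free and a subgroup of finite index injects into $\Gamma$. So $\pi_1W_i$ injects, which excludes the twisted bundle. If there are two caps, then $W_i=M$ and $\Gamma$ is virtually cyclic or contains a Klein bottle group, which is false.

\smallskip
\emph{There is an essential chart.} We claim that $Z_i=\Sigma(t_i)$ satisfies the hypothesis of (C3). With respect to $\hat g(t_i)$, these tori have area tending to zero. They have bounded Gauss curvature, by Schoen's estimate for stable minimal surfaces \cite{Sc} applied in local covers. They therefore collapse along circles, so every point of $Z_i$ lies on an essential simple loop in $Z_i$ whose length tends to zero uniformly. These loops are primitive.

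By (C1), a limit $(X,p)$ with $p_i\in Z_i$ does not have dimension $3$. Suppose it has dimension $2$. Since $Z_i$ is connected and does not lie in a solid torus, we can move $p_i$ in $Z_i$ so that $p$ is not a cone point. The short primitive loop at $p_i$ then lies in the circle bundle given by (C2). So the fibers of that bundle are primitive, contradicting Lemma \ref{nofat}. This proves the claim, and (C3) gives an essential chart.

\smallskip
\emph{Essential charts are small.} The shortest closed geodesics of a flat two-torus of diameter $d$ fiber it over a circle of length at least $cd$. Hence an essential chart of size $d$ is a circle bundle with primitive fibers over an annulus of area at least $crd$. By Lemma \ref{nofat}, the sizes of all essential charts tend to zero as $t\to\infty$.

\smallskip
\emph{Essential charts cover $M$.} Let $p_i$ be the center of an essential chart and $Z_i$ its central torus. By the previous step, every limit based in $Z_i$ has dimension $1$. So for large $i$, all points within distance $1$ of $p_i$ are centers of essential charts. Since the sequences were arbitrary, at every large wide time the set of centers of essential charts is nonempty and contains the $1$-neighborhood of each of its points. Thus it equals $M$. Now apply (C3) with $Z_i=M$.
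\end{proof}

\section{Fourier expansion along the fibers}\label{s:fourier}

\subsection{The averaged metric}
Let $T$ be a large wide time. We keep the fibration given by Proposition \ref{fib} at time $T$ for all $t\in[T,2T]$. The charts stretch the collapsing directions to unit scale. By \eqref{shi} and the flow equation, all derivatives of $g(Ts)/T$ in the chart coordinates and in $s\in[1,2]$ are uniformly bounded.

Let $h(t)$ be the average of $g(t)$ over the translations of the fibers. By \eqref{affine} this is a well-defined invariant metric, and $G,P,\E,L$ now refer to it. Define $\eps=\eps(T)$ by
\begin{equation}\label{eps}
\frac1{\eps^2T}=\min\left\{G^{-1}(\xi,\xi)\;:\;\xi\in\Lambda^*\setminus\{0\},\ y\in\R\right\}\qquad\text{at time }T.
\end{equation}
In a two-dimensional lattice, the longer vector of a reduced basis has length comparable to the inverse length of the shortest dual vector. So $\eps$ is comparable to the largest size of a chart, and $\eps(T)\to0$.

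\begin{lem}\label{avg}
For all $k$ and $N$, the difference $(g(Ts)-h(Ts))/T$ and its derivatives of order at most $k$, in the charts and in $s$, are bounded by $C_{k,N}\,\eps^N$.
\end{lem}
\begin{proof}
Let $f$ be a derivative of a coefficient of $g(Ts)/T$, and expand it as $\sum_\xi f_\xi(y,s)e^{2\pi\sqrt{-1}\,\xi(x)}$. The term $f_0$ is the corresponding quantity for $h$. Parseval's identity gives $\sum|\xi|^{2N}|f_\xi|^2\leq C_N$. By \eqref{eps} the frequencies form a $(c/\eps)$-separated subset of the plane. So for $N\geq2$,
$$\sum_{\xi\neq0}|f_\xi|\leq C_N\Big(\sum_{\xi\neq0}|\xi|^{-2N}\Big)^{1/2}\leq C_N\,\eps^N.\qedhere$$
\end{proof}

Thus $h(t)$ solves the Ricci flow up to an invariant error, and \eqref{ricci} gives
\begin{equation}\label{red}
G^{-1}\partial_tG=P'+\tfrac12(\tr P)P+O(\eps/t),\qquad\partial_t(dy)=\big(\tfrac12\tr P'+\tfrac14\E+O(\eps/t)\big)\,dy .
\end{equation}
The errors may be differentiated in $y$, each derivative contributing a factor $t^{-1/2}$. The chart bounds also give $|P|\leq Ct^{-1/2}$, $|\E'|\leq Ct^{-3/2}$ and $|\partial_t\E|\leq Ct^{-2}$.

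Let $\Box=\partial_t-\Delta_{h(t)}$. For $v\in V\setminus\{0\}$ let $q(v)$ be the length of the component of $Pv/|v|$ orthogonal to $v$. Since $P$ is self-adjoint, $q(v)^2\leq\E/2$.

\begin{lem}\label{evol}
For nonzero $v\in V$ and $\xi\in V^*$ we have, on $[T,2T]$,
\begin{align}
\Box\E&=-\tfrac12\E^2-2|P'|^2+O(\eps/t^2),\label{e1}\\
\Box\log G(v,v)&=-q(v)^2+O(\eps/t),\label{e2}\\
\Box\log G^{-1}(\xi,\xi)&=-q(G^{-1}\xi)^2+O(\eps/t),\label{e3}\\
\Box\log\det G&=O(\eps/t),\label{e4}\\
\frac{dL}{dt}&=\frac14\int\E\,dy+O(\eps L/t).\label{e5}
\end{align}
\end{lem}
\begin{proof}
We omit the errors; the exact computation is that of \cite{LS}. With $B=G^{-1}\partial_tG$, equations \eqref{red} give
$$\partial_tP=B'+[P,B]-\big(\tfrac12\tr P'+\tfrac14\E\big)P=\Delta P+[P,P']-\tfrac14\E P.$$
Taking the trace against $2P$ yields \eqref{e1}. At a point where $|v|=1$ we have
$$\partial_t\log G(v,v)=\langle Bv,v\rangle,\quad(\log G(v,v))'=\langle Pv,v\rangle,\quad(\log G(v,v))''=\langle P'v,v\rangle+q(v)^2,$$
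which gives \eqref{e2}. Similarly, for $\psi=-\log G^{-1}(\xi,\xi)$ and $v$ the unit vector along $G^{-1}\xi$,
\begin{equation}\label{psi}
\partial_t\psi=\langle P'v,v\rangle+\tfrac12(\tr P)\psi',\qquad\psi'=\langle Pv,v\rangle,\qquad\psi''=\langle P'v,v\rangle-q(v)^2,
\end{equation}
which gives \eqref{e3}. The trace of the first equation in \eqref{red} is \eqref{e4}, and the integral of the second is \eqref{e5}.
\end{proof}

\subsection{Changing the fibration}
If $2T$ is also wide, there are two fibrations at time $2T$. We mark the objects associated with the new one by a tilde, and regard $G,\tilde G,\E,\tilde\E$ as functions on $\tilde M$.

\begin{lem}\label{switch}
We have $\tilde\Lambda=\Lambda$. At time $2T$, with $\eps=\eps(T)$,
$$\tilde G=(1+O(\eps))G,\qquad\tilde\E=\E+O(\eps/T),\qquad\tilde L=(1+O(\eps))L .$$
\end{lem}
\begin{proof}
Rescale so that $T=1$, and fix $p\in\tilde M$. A short loop lies in a chart of either fibration. So both $\Lambda$ and $\tilde\Lambda$ are generated by the elements $\gamma\in\Gamma$ which move $p$ by less than a small fixed constant, and they coincide. For such $\gamma$, both $|K_\gamma|$ and $|\tilde K_\gamma|$ are comparable to $d(p,\gamma p)$. In particular $\eps(2T)\leq C\eps$.

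In a chart $\gamma$ is a translation, so Taylor's formula for the exponential map of $g(2T)$ gives
$$\exp_x^{-1}(\gamma x)=K_\gamma(x)+O\big(d(p,\gamma p)^2\big)$$
in $C^1$ for $x$ near $p$. The same holds for $\tilde K_\gamma$, with the same left-hand side. Apply this to a basis of $\Lambda$ which is reduced at $p$. Its vectors have length $O(\eps)$ and make an angle bounded away from $0$ and $\pi$. By linearity, $\tilde K_v-K_v=O(\eps|K_v|)$ in $C^1$ for all $v\in V$. Together with Lemma \ref{avg}, this shows that $G$ and $\tilde G$ agree in $C^1$ up to a relative error $O(\eps)$. The first two claims follow.

The shortest $h$-length of a loop which generates $\Gamma/\Lambda$ lies between $L$ and $L+C\eps$, and similarly for $\tilde h$. The two metrics are $(1+C\eps)$-bi-Lipschitz, and $L\geq c$ because $T$ is wide. This gives the last claim.
\end{proof}

\subsection{The length of the base}
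A \emph{chain} is a sequence of wide times $T_k=2^kT_0$, $0\leq k\leq m$, with $T_0$ large. Along a chain we use the fibration chosen at $T_k$ on the interval $[T_k,T_{k+1})$. Put $\eps_k=\eps(T_k)$ and $L_k=L(T_k)$, and let
$$\mu(t)=\max\big(t\max\E-2,\,0\big).$$

\begin{lem}\label{length}
With $C$ independent of the chain,
$$\int_{T_0}^{T_m}\mu\,\frac{dt}t\leq C+C\sum_{k<m}\eps_k,\qquad\log\frac{L_m}{\sqrt{T_m}}\leq\log\frac{L_0}{\sqrt{T_0}}+C+C\sum_{k<m}\eps_k .$$
\end{lem}
\begin{proof}
For $z\geq2$ we have $z-\frac12z^2\leq-(z-2)$. So \eqref{e1} and the maximum principle give $t\,d\mu/dt\leq-\mu+C\eps_k$ almost everywhere on $[T_k,T_{k+1})$. By Lemma \ref{switch}, $\mu$ jumps by at most $C\eps_k$ at $T_{k+1}$. Since $0\leq\mu\leq C$, integration gives the first inequality. By \eqref{e5},
$$t\,\frac d{dt}\log L\leq\frac12+\frac\mu4+C\eps_k,$$
and $\log L$ also jumps by at most $C\eps_k$. This gives the second.
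\end{proof}

\section{The diameter bound}\label{s:diam}
It remains to bound $\sum\eps_k$, that is, to bound the divisors in \eqref{eps} from below.

\subsection{Manifolds of type Sol}
Here $b_1(M)=1$, so $\Lambda=\Z^2$ for every fibration. All large times are wide, so we may fix one infinite chain.

\begin{prop}\label{sol}
If $\tr A>2$, then $\eps_k\leq CT_k^{-1/2}$ and $|\log\det G|\leq C$.
\end{prop}
\begin{proof}
Let $e_\pm\in V$ be eigenvectors of $A$. Their slopes are conjugate quadratic irrationals. Hence $\xi\mapsto\xi(e_+)\xi(e_-)$ is a nonzero multiple of an integral binary quadratic form with no nontrivial rational zero. This gives Liouville's inequality
$$|\xi(e_+)|\,|\xi(e_-)|\geq c>0\qquad\text{for all }\xi\in\Lambda^*\setminus\{0\}.$$
The eigenvalues of $A$ are reciprocal, so the function
$$\Phi=\log G(e_+,e_+)+\log G(e_-,e_-)$$
descends to $M$. The Cauchy-Schwarz inequality gives
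$$G^{-1}(\xi,\xi)\geq\frac{|\xi(e_+)|}{|e_+|}\cdot\frac{|\xi(e_-)|}{|e_-|}\geq c\,e^{-\Phi/2}.$$
On the other hand, \eqref{e2}, the maximum principle and Lemma \ref{switch} show that
$$\max\Phi(T_{k+1})\leq\max\Phi(T_k)+C\eps_k.$$
Therefore
\begin{equation}\label{boot}
\eps_k^2\,T_k\leq C\exp\Big(C\sum_{j<k}\eps_j\Big).
\end{equation}
Since $\eps_j\to0$, the exponent is $o(k)$, and so $\eps_k\leq C2^{-k/4}$. Then $\sum\eps_j$ converges, and \eqref{boot} improves to $\eps_k^2T_k\leq C$. The bound on $\log\det G$ follows from \eqref{e4} and Lemma \ref{switch}.
\end{proof}

\subsection{Manifolds of type $\R^3$ and Nil}
In these cases the fiber subgroup may change from one chain to another, so we need an estimate that is uniform over all chains.

\begin{prop}\label{nil}
There are $\delta>0$ and $C$ such that $\eps_k\leq C2^{-\delta k}$ along every chain.
\end{prop}
\begin{proof}
For $\xi\in\Lambda^*\setminus\{0\}$ and a constant $0<\kappa\leq\frac14$, consider
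$$\Psi=-\log G^{-1}(\xi,\xi)+\kappa t\E .$$
Its maximum over $\xi$ and $y$ is attained, by periodicity. At time $T_k$ this maximum equals $\log(\eps_k^2T_k)+O(1)$. We estimate $\partial_t\Psi$ at a maximum point in two ways.

There we have $\psi'=-\kappa t\E'$, in the notation of \eqref{psi}. So \eqref{psi} and the bounds after \eqref{red} give
\begin{equation}\label{first}
t\,\partial_t\Psi\leq t|P'|+C_1\kappa+C\eps_k,
\end{equation}
with $C_1$ independent of $\kappa$. We fix $\kappa$ so that $C_1\kappa\leq\frac14$.

We also have $\partial_t\Psi\leq\Box\Psi$ there. Write $z=t\E\leq2+\mu$. Then \eqref{e1}, \eqref{e3} and $q^2\leq\E/2$ give
\begin{equation}\label{second}
t\,\partial_t\Psi\leq\frac z2+\kappa\Big(z-\frac{z^2}2\Big)-2\kappa t^2|P'|^2+C\eps_k\leq1+\frac\mu2-2\kappa t^2|P'|^2+C\eps_k .
\end{equation}
For the last step, note that $\frac z2+\kappa(z-\frac{z^2}2)$ increases to $1$ on $[0,2]$ and is at most $z/2$ for $z\geq2$.

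Use \eqref{first} if $t|P'|\leq\frac12$, and \eqref{second} otherwise. In both cases
$$t\,\frac d{dt}\max\Psi\leq1-\frac\kappa2+\frac\mu2+C\eps_k .$$
By Lemma \ref{switch}, $\max\Psi$ jumps by at most $C\eps_k$ at $T_{k+1}$. Integrating and using Lemma \ref{length}, we get
$$2\log\eps_k\leq2\log\eps_0+C-\frac{\kappa\log2}2\,k+C\sum_{j<k}\eps_j .$$
If $T_0$ is large enough, every $\eps_j$ is so small that the last sum is at most $\frac14\kappa k\log2$. The claim follows with $\delta=\kappa/8$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By \eqref{shi} it is enough to consider the times $2^jT_*$, where $T_*$ is large and fixed. If such a time is not wide, \eqref{diam} holds there. Otherwise it is the last term $T_m$ of a longest chain with $T_0\geq T_*$. Then either $T_0=T_*$ or $T_0/2$ is not wide. In both cases $L_0\leq C\diam(M,g(T_0))\leq C\sqrt{T_0}$.

By Propositions \ref{sol} and \ref{nil}, the sum $\sum\eps_k$ is bounded. Lemma \ref{length} then gives $L_m\leq C\sqrt{T_m}$, and hence
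$$\diam(M,g(T_m))\leq C\big(L_m+\eps_m\sqrt{T_m}\big)\leq C\sqrt{T_m}.$$

For the type $\Sol$, Proposition \ref{sol} says that the fibers have bounded diameter, and area bounded above and below. Their systoles are therefore bounded below, and by the chart bounds so is the injectivity radius of $M$. The volume is comparable to $L$, which is comparable to $\sqrt t$ since all large times are wide. \qed

\smallskip
Lastly we prove Corollary \ref{kor}. Parts (2) and (3) follow from \eqref{curv}, Theorem \ref{main} and \cite[Theorem 1.2]{Lo}.

For (1) we may assume $M=\T^3$. The same theorem gives $\diam(M,\hat g(t))\to0$. Take $t_i\to\infty$ and rescale $g(t_i)$ to have diameter $1$. By \eqref{shi}, the curvature and all its derivatives tend to zero. By the almost flat theorem, in the form given in \cite[\S\S3--4]{CFG}, these metrics differ from flat metrics by tensors which tend to zero in every $C^k$ norm.

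A flat torus of bounded diameter has a finite cover with systole at least $1$ and bounded diameter: multiply the vectors of a reduced basis by suitable integers. So, along a subsequence, suitable finite covers converge smoothly to a flat torus. By \cite{GIK}, a Ricci flow starting close enough to a flat torus converges exponentially fast to a flat metric. For large $i$ this applies to the lift of $g(t)$, $t\geq t_i$, and hence to $g(t)$. \qed

\begin{rmk}
The proof of Proposition \ref{nil} does not use the monodromy, but it only gives a small exponent. The sharp bound of Proposition \ref{sol}, and with it the second half of Theorem \ref{main}, comes from Liouville's inequality. By Lemma \ref{avg}, it also shows that on a $\Sol$ torus bundle $g(t)$ is within $O(t^{-N})$ of an invariant metric for every $N$.
\end{rmk}

\section{Manifolds of type $\HH^2\times\R$}\label{s:example}
In this section we prove Theorem \ref{example}. It is convenient to start the flow at $t=1$. The constants $c$ and $C$ are now universal.

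\subsection{Warped products}
Consider metrics $h+e^{2u}d\theta^2$ on $F\times\mathbb S^1$, where $h$ is a metric and $u$ a function on $F$. The Ricci flow preserves this form and is immortal \cite[Theorem 1.1]{LS}. After pulling back by diffeomorphisms of $F$, it becomes List's system \cite{Li}
\begin{equation}\label{list}
\partial_th=-Rh+2\,du\otimes du,\qquad\partial_tu=\Delta u,
\end{equation}
where $R$ is the scalar curvature of $h$. With $S=R-|\nabla u|^2$ and $\Box=\partial_t-\Delta_h$, we have $\partial_t\,dA=-S\,dA$ and
\begin{equation}\label{listev}
\Box|\nabla u|^2=-2|\nabla^2u|^2-2|\nabla u|^4,\qquad\Box S=S^2+|\nabla u|^4+2(\Delta u)^2 .
\end{equation}

Let $F_+$ be a one-holed torus with $R=-1$ and with geodesic boundary $\sigma$ of length $\ell$. Let $(F,h(1))$ be its double, $\iota$ the reflection in $\sigma$, and $\rho$ the signed distance from $\sigma$. Fix a smooth odd nondecreasing function $\chi$ equal to $1$ on $[1,\infty)$, and set
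$$u(1)=\eta\,\chi(\rho).$$
We first choose $\eta>0$ small, and then $\ell$ small depending on $\eta$. The function $u(1)$ is smooth by the collar lemma.

The system \eqref{list} is invariant under $u\mapsto-u$. So $\iota^*h=h$ and $\iota^*u=-u$ for all $t$. In particular $\sigma$ remains a geodesic, and $u=0$ on $\sigma$.

\begin{lem}\label{pinch}
If $\eta$ is small, then for all $t\geq1$ the metric $\hat h=h/t$ has Gauss curvature in $[-1,-\frac14]$, the $\hat h$-length of $\sigma$ is at most $\sqrt2\,\ell$, and $t|S|\leq2$.
\end{lem}
\begin{proof}
By \eqref{listev} we have $\Box(u^2+2t|\nabla u|^2)\leq0$, so $t|\nabla u|^2\leq C\eta^2$. Also $\Box S\geq S^2$ and $S(1)\geq-2$, so $R\geq S\geq-2/(2t-1)$.

Put $W=R+|\nabla u|^2=S+2|\nabla u|^2$. Since $(\Delta u)^2\leq2|\nabla^2u|^2$, we get $\Box W\leq S^2$. Initially $W<-\frac12$. At a first point where $tW=-\frac12$ we would have
$$0\leq t\,\Box(tW)\leq tW+(tS)^2\leq-\tfrac14+C\eta^2<0 .$$
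Hence $tR\leq tW<-\frac12$ for all $t$.

Finally, $u$ vanishes on $\sigma$, so the logarithmic derivative of the $h$-length of $\sigma$ is at most $\max(-R/2)\leq1/(2t-1)$. This length is therefore at most $\ell\sqrt{2t-1}$.
\end{proof}

\subsection{Decay of the energy}
From now on all norms, derivatives and integrals are taken on $F_+$ with respect to $\hat h(t)$, unless stated otherwise. Let $\bar u$ be the mean of $u$ on $F_+$, and put
$$E=\int|\nabla u|^2,\qquad D=2\int(\Delta u)^2+\int|\nabla u|^4 .$$
By \eqref{listev}, the Bochner formula on $F$ and the symmetry,
\begin{equation}\label{energy}
t\,\frac{dE}{dt}=-D .
\end{equation}
Let $r$ be the distance from $\sigma$, and set $U=\{r<1\}\subset F_+$ and $\varphi=\min(r,1)$. Lemma \ref{pinch} gives $|U|\leq C\ell$ and $2\pi\leq|F_+|\leq8\pi$.

\begin{lem}\label{poinc}
If $\ell$ is small, then $\int(u-\bar u)^2\leq16E$ and $\bar u^2|U|\leq CE$.
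\end{lem}
\begin{proof}
Let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of the Laplacian on $F$. A metric of curvature $-1$ in genus two has $\lambda_2>\frac14$, by \cite{OR}. By the maximum principle for the conformal factor, $\hat h$ lies between $1$ and $4$ times such a metric. So $\lambda_2(\hat h)>\frac1{16}$.

The odd extension of $\varphi$ has Rayleigh quotient at most $C\ell<\frac1{16}$. Thus $\lambda_1$ belongs to an odd eigenfunction, and every nonconstant even eigenfunction has eigenvalue greater than $\frac1{16}$. Applying this to the even extension of $u|_{F_+}$ gives the first inequality.

Along minimizing geodesics normal to $\sigma$, the area element in $U$ lies between $1$ and $\cosh1$. Since $u=0$ on $\sigma$, integration along them gives $\int_Uu^2\leq CE$. Together with the first inequality, this gives the second.
\end{proof}

\begin{lem}\label{loj}
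Whenever $\bar u\geq\eta/2$, we have $D\geq c\,\eta^2E$.
\end{lem}
\begin{proof}
The function $u-\bar u\varph$ vanishes on $\sigma$, and Lemma \ref{poinc} gives $\|u-\bar u\varphi\|_{L^2}\leq C\sqrt E$. Integrating by parts and using H\"older's inequality,
\begin{align*}
E&=-\int(u-\bar u\varphi)\Delta u+\bar u\int_U\langle\nabla u,\nabla\varphi\rangle\\
&\leq C\sqrt{ED}+\bar u\,|U|^{3/4}D^{1/4}\leq C\sqrt{ED}+C\,\bar u^{-1/2}E^{3/4}D^{1/4}.
\end{align*}
One of the last two terms is at least $E/2$, and in either case the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{example}}
For small $\ell$ we have $\bar u(1)\geq\frac34\eta$ and $E(1)\leq C\eta^2\ell$. The mean of $u$ evolves by
$$t\,\frac{d\bar u}{dt}=\frac1{|F_+|}\int\big(\Delta u-(u-\bar u)\,tS\big),$$
where $S$ is still computed with respect to $h$. As long as $\bar u\geq\eta/2$, we have $E>0$, and Lemmas \ref{pinch}--\ref{loj} and \eqref{energy} give
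$$t\,\Big|\frac{d\bar u}{dt}\Big|\leq C\big(\sqrt D+\sqrt E\big)\leq\frac C{\eta^2}\cdot\frac D{\sqrt E}=-\frac{2C}{\eta^2}\,t\,\frac{d\sqrt E}{dt}.$$
Hence $|\bar u(t)-\bar u(1)|\leq C\eta^{-2}\sqrt{E(1)}\leq C\sqrt\ell/\eta$. Choose $\ell$ so that this is less than $\eta/8$. Then $\bar u\geq\eta/2$ for all time.

Lemma \ref{loj} and \eqref{energy} now give $E(t)\leq E(1)\,t^{-c\eta^2}$. By Lemma \ref{poinc}, $|U|\leq Ct^{-c\eta^2}$. A unit ball of $(F,\hat h)$ centered on $\sigma$ has area at most $2|U|$. The Bishop-Gromov inequality then gives
$$4\pi\leq\area(F,\hat h)\leq C\,|U|\,e^{\diam(F,\hat h)},$$
so that $\diam(F,\hat h(t))\geq c\eta^2\log t-C$. The projection $F\times\mathbb S^1\to F$ is a Riemannian submersion, and the theorem follows after translating time. \qed

\begin{rmk}
We have not treated the type $\widetilde{\mathrm{SL}}_2$, where the symmetry $u\mapsto-u$ is lost. Nor do we determine which Seifert manifolds with hyperbolic base admit a flow violating \eqref{diam}.
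\end{rmk}

\end{document}
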